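\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\e{{\epsilon}}

\begin{document}

\title[Links, CR manifolds and non-positive curvature]{Simplicial volume and non-positive curvature for links and strictly pseudoconvex CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed strictly pseudoconvex CR manifold of dimension $2n-1\geq 5$, for instance the link of an isolated complex singularity. We prove that the simplicial volume of $M$ is zero and that $M$ has no map of non-zero degree to a closed manifold of non-positive curvature. In particular, no closed hyperbolic manifold of dimension at least five carries a strictly pseudoconvex CR structure, spherical or not. More precisely, bounded cohomology classes and classes induced from CAT(0) groups vanish on $M$ above degree $n$, and this range is optimal. We also cover $M$ by pieces with abelian image in $\pi_1(M)$, which gives the Singer conjecture for $M$ when it is aspherical.
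\end{abstract}

\maketitle

\section{Introduction}

Links of isolated complex singularities and boundaries of Stein domains have a geometric structure in common: they are strictly pseudoconvex CR manifolds. In dimension three this structure does not restrict the topology, because every closed orientable $3$-manifold has a contact structure and integrability is automatic. Even spherical CR structures, those locally isomorphic to the unit sphere of $\bC^2$, exist on some closed hyperbolic $3$-manifolds, as R. Schwartz showed in \cite{Sch}. Links of surface singularities are much more special. By Mumford's plumbing description \cite{Mu} they are graph manifolds, so none of them is hyperbolic.

From dimension five on, integrability is a genuine condition, and one wants to know which closed manifolds can satisfy it. For links this is Problem 1 of J. Koll\'ar's survey \cite{Ko}. The fundamental group alone gives no obstruction, since M. Kapovich and J. Koll\'ar \cite{KK} realized every finitely presented group by a link. The obstructions found so far involve products of cohomology classes. L. Bungart \cite{Bu} and P. Popescu-Pampu \cite{PP}, extending a theorem of A. Durfee and R. Hain on links \cite{DH}, proved the following for closed strictly pseudoconvex CR manifolds of dimension $2n-1\geq 5$: a product of rational classes of degrees at most $n-2$ vanishes if its total degree is at least $n+1$. Y. Takeuchi \cite{Ta} obtained a related constraint on Chern classes.

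These results exclude tori, but they apply only to manifolds with enough cohomology in low degrees. They do not decide the following question.

\medskip
\noindent\emph{Can a closed manifold of dimension at least five which is hyperbolic, or more generally non-positively curved, carry a strictly pseudoconvex CR structure?}
\medskip

Contact topology does not decide it either. Every closed hyperbolic manifold has a stably parallelizable finite cover \cite{Su}, and in odd dimensions such a cover is a contact manifold \cite{BEM}. We show that the answer is no.

All manifolds and CR structures are smooth, and cohomology has real coefficients. Bounded cohomology is denoted by $H_b^*$. We call a discrete group \emph{non-positively curved} if it acts on a complete CAT(0) space by semisimple isometries and with finite point stabilizers. The fundamental group of a closed manifold of non-positive sectional curvature is an example. So is any subgroup of a CAT(0) group, that is, of a group acting properly and cocompactly by isometries on a proper CAT(0) space \cite[II.6.10]{BH}. We prove the following.

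\begin{theo}\label{main}
Let $M$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n-1$, with $n\geq 3$. Then:
\begin{itemize}
\item[$(i)$] $M$ has a finite cover by connected open sets $U$ such that the image of each $\pi_1(U)$ in $\pi_1(M)$ is abelian and no point lies in more than $2n-1$ of the sets.
\item[$(ii)$] The comparison map $H_b^k(M)\to H^k(M)$ is zero for $k\geq n+1$.
\item[$(iii)$] For every homomorphism $\rho$ from $\pi_1(M)$ to a non-positively curved group $\Gamma$, the induced map $\rho^*:H^k(\Gamma)\to H^k(M)$ is zero for $k\geq n+1$.
\end{itemize}
If $M$ is the link of a normal isolated singularity, these statements hold for every $n\geq 2$, and $(ii)$ and $(iii)$ also hold for $k=n$.
\end{theo}

The case of the top degree answers the question.

\begin{cor}\label{cor1}
A closed connected strictly pseudoconvex CR manifold of dimension at least five has zero simplicial volume, and it has no map of non-zero degree to a closed oriented manifold of non-positive sectional curvature. In particular, a closed non-positively curved manifold of dimension at least five has no spherical CR structure, has no holomorphically fillable contact structure, and is not the link of an isolated complex singularity.
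\end{cor}

Singer's conjecture predicts that all $L^2$-Betti numbers of a closed aspherical manifold of odd dimension are zero. We obtain it for CR manifolds.

\begin{cor}\label{cor2}
Let $M$ be a closed connected aspherical strictly pseudoconvex CR manifold of dimension at least five. Then all the $L^2$-Betti numbers of its universal cover vanish. Moreover $\pi_1(M)$ is neither word hyperbolic nor a subgroup of a CAT(0) group.
\end{cor}

In section \ref{sec2} we fill $M$ by a Stein space and resolve its singularities. This gives a complex manifold $Y$ with boundary $M$ and a normal crossing divisor $E$. The same filling is used in \cite{Bu,PP,Ta}, and the facts collected there are essentially known. The important ones are that $M$ and $Y\setminus E$ have the same fundamental group, and that a class of high degree which extends to $Y$ vanishes on $M$.

In section \ref{sec3} we cut $M$ into pieces modelled on the local form of $E$, which proves $(i)$. In section \ref{sec4} we give a criterion for a class on $Y\setminus E$ to extend across $E$, and deduce $(ii)$. Both sections rely on the method of amenable covers of M. Gromov \cite{Gro} and N. Ivanov \cite{Iv}.

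In section \ref{sec5} we prove that a meridian of $E$ has a fixed point in every semisimple action on a complete CAT(0) space, and deduce $(iii)$. The last section contains the proofs of the corollaries, and examples showing that the hypotheses and the range $k\geq n+1$ cannot be improved.

\section{A description of the filling in terms of its resolution}\label{sec2}

We treat the two cases of Theorem \ref{main} together. Put $k_0=n+1$ in the general case and $k_0=n$ in the case of a link.

In the general case $M$ is embeddable by Boutet de Monvel's theorem \cite{BM}. By \cite{HL} and \cite[Theorem 8.1]{Le}, it is then the boundary of a strictly pseudoconvex domain $\Omega$ in a projective manifold of dimension $n$. Enlarge $\Omega$ slightly to a strictly pseudoconvex domain $\Omega'$. By Grauert's theorem \cite{Gra}, contracting a compact analytic subset of $\Omega$ to finitely many points turns $\Omega'$ into a normal Stein space $V'$. Let $V\subset V'$ be the image of $\overline\Omega$. It is compact and connected, its boundary is $M$, and it is smooth near $M$. Fix a non-empty finite set $P\subset V\setminus M$ containing all its singular points.

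In the case of a link, let $V$ be the intersection of the singularity with a small closed ball, and let $P$ be the centre of the ball.

In both cases, blow up $P$ and continue with blow-ups whose centres lie over $P$. Hironaka's theorem provides a map $\pi:Y\to V$ with these properties:
\begin{itemize}
\item[$\bullet$] $Y$ is a compact connected complex manifold with boundary $M$;
\item[$\bullet$] $E:=\pi^{-1}(P)=\bigcup_{i=1}^sE_i$ is a simple normal crossing divisor, and $\pi$ identifies $Y^*:=Y\setminus E$ with $V\setminus P$;
\item[$\bullet$] there are positive integers $m_i$ such that the divisor $-\sum_i m_iE_i$ is ample on every $E_j$.
\end{itemize}
The last property holds because minus the exceptional divisor of a blow-up is relatively ample. It implies that each $E_j$ is projective.

An \emph{adapted polydisk} is a coordinate polydisk $\Delta\subset Y\setminus M$ in which $E$ has equation $z_1\cdots z_r=0$, where $0\leq r\leq n$. A \emph{meridian} of $E_i$ is the oriented boundary of a small complex disk transverse to $E_i$ at a smooth point of $E$. Meridians of $E_i$ determine a single conjugacy class in $\pi_1(Y^*)$. We shall use repeatedly the following observation.

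\medskip
\noindent$(*)$ If $\Delta$ is an adapted polydisk, then $\pi_1(\Delta\setminus E)\cong\bZ^r$, and this group is generated by meridians.
\medskip

\begin{lemma}\label{morse}
There is a continuous function $\varphi:V\to[0,1]$, smooth on $V\setminus P$, with $\varphi^{-1}(0)=P$ and $\varphi^{-1}(1)=M$, which has finitely many critical points on $V\setminus P$. All of them lie off $M$, are non-degenerate and have index at most $n$. In the case of a link, $\varphi$ can be chosen without critical points.
\end{lemma}

\begin{proof}
For a link, take a multiple of the squared distance to the centre.

In general, since $V'$ is Stein, there are holomorphic functions $h_1,\dots,h_N$ on $V'$ whose common zero set in $V$ is $P$, which generate the maximal ideal at each point of $P$, and which define an immersion of $V\setminus P$. The function $\sigma=\sum|h_j|^2$ is strictly plurisubharmonic on $V\setminus P$. Near a point of $P$ it is the squared distance to that point in a local embedding, so it has no critical points in a punctured neighbourhood of $P$.

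Let $\psi$ be a strictly plurisubharmonic defining function for $M$ on a collar $\{-2\delta\leq\psi\leq0\}\subset V\setminus P$. For a large constant $c$, let $\varphi$ be the regularized maximum of $\sigma$ and $c(\psi+\delta)$ on the collar, and let $\varphi=\sigma$ elsewhere. Then $\varphi$ is smooth and strictly plurisubharmonic on $V\setminus P$. It equals $c(\psi+\delta)$ near $M$ and attains its maximum exactly on $M$.

Divide $\varphi$ by $c\delta$, and make it a Morse function by a $C^2$-small perturbation with compact support in $V\setminus(P\cup M)$. It remains strictly plurisubharmonic, and therefore its critical points have index at most $n$.
\end{proof}

Choose a small $\e>0$ below all the critical values of $\varphi$, and set
$$T:=\pi^{-1}\{\varphi\leq\e\},\qquad W:=\pi^{-1}\{\varphi\geq\e\}.$$
Thus $T$ is a resolution of a union of conical neighbourhoods of the points of $P$. We need the following consequence of the decomposition theorem, due to Goresky and MacPherson \cite{GM} (see also \cite{NA} and \cite[Chapter 6]{PS}):
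\begin{equation}\label{gm}
\text{the restriction } H^k(T)\to H^k(T\setminus E)\text{ is zero for } k\geq n.
\end{equation}

\begin{lemma}\label{filling}
With the notation above:
\begin{itemize}
\item[$(a)$] The inclusion $M\subset Y^*$ induces an isomorphism of fundamental groups.
\item[$(b)$] The restriction $H^k(Y)\to H^k(Y^*)$ is zero for $k\geq k_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $Y^*$ deformation retracts onto $W$. In the case of a link, $W$ is a collar of $M$. In the general case, Morse theory for $-\varphi$ shows that $W$ is obtained from $M$, up to homotopy, by attaching cells of dimension at least $n$. Since $n\geq3$, we get $(a)$.

Morse theory for $\varphi$ shows that $Y$ is obtained from $T$, up to homotopy, by attaching cells of dimension at most $n$, and no cells at all in the case of a link. Hence $H^k(Y)\to H^k(T)$ is injective for $k\geq k_0$.

Let $\alpha\in H^k(Y)$ with $k\geq k_0$. By \eqref{gm}, its restriction to $T$ comes from a class
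$$\beta\in H^k(T,T\setminus E)\cong H^k(Y,Y^*).$$
The image of $\beta$ in $H^k(Y)$ has the same restriction to $T$ as $\alpha$, so it equals $\alpha$. Therefore $\alpha$ vanishes on $Y^*$.
\end{proof}

\section{A cover by abelian pieces}\label{sec3}

We push $M$, inside $Y^*$, close to a compact set of smaller dimension, and then cover that set by pieces of adapted polydisks.

Choose a Riemannian metric on $V\setminus P$ and put $\xi=-u\nabla\varphi$, where $u$ is a positive smooth function small enough that $|d\varphi(\xi)|\leq\varphi$. The field $\xi$ points inwards along $M$, and the inequality prevents its orbits from reaching $P$ in finite time. So it defines maps $\Phi_t:V\setminus P\to V\setminus P$ for all $t\geq0$. Since $\varphi$ does not increase along orbits, each $\Phi_t$ extends continuously to $V$ by the identity on $P$. The sets
$$K_t:=\pi^{-1}(\Phi_t(V))$$
are compact and decrease as $t$ grows. Let $K\subset Y\setminus M$ be their intersection.

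\begin{lemma}\label{dimension}
The covering dimension of $K$ is at most $2n-2$.
\end{lemma}

\begin{proof}
Let $x\in K\setminus E$. Its backward orbit is defined for all times and stays in the compact set $\{\varphi\geq\varphi(x)\}$. It therefore converges to a critical point of $\varphi$. Thus $K$ is contained in the union of $E$ and the unstable manifolds of $\xi$.

The real dimension of $E$ is $2n-2$. By Lemma \ref{morse}, the unstable manifolds have dimension at most $n\leq2n-2$. So $K$ lies in a countable union of compact sets of dimension at most $2n-2$, and the countable sum theorem of dimension theory finishes the proof.
\end{proof}

Cover $K$ by adapted polydisks. By Lemma \ref{dimension}, this cover has a finite refinement by relatively open sets $O_a\subset K$ such that no point lies in more than $2n-1$ of them. Choose adapted polydisks $\Delta_a\supset O_a$ and a distance $d$ on $Y$, and define
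$$\widetilde O_a:=\{y\in\Delta_a:\ d(y,O_a)<d(y,K\setminus O_a)\},$$
with the convention $d(y,\emptyset)=\infty$. This is an open subset of $Y$ containing $O_a$. If $y\in\widetilde O_a$, every point of $K$ nearest to $y$ belongs to $O_a$. Hence no point of $Y$ lies in more than $2n-1$ of the sets $\widetilde O_a$.

By compactness, $K_t\subset\bigcup_a\widetilde O_a$ for some $t$. Consider the map
$$g:=\Phi_t|_M:M\to Y^*.$$
It is homotopic to the inclusion, so it induces an isomorphism of fundamental groups by Lemma \ref{filling}$(a)$. The connected components of the sets $g^{-1}(\widetilde O_a)$ form an open cover of $M$ in which no point lies in more than $2n-1$ sets.

Let $U$ be a component of $g^{-1}(\widetilde O_a)$. The homomorphism $\pi_1(U)\to\pi_1(Y^*)$ induced by $g$ factors through $\pi_1(\Delta_a\setminus E)$, which is abelian by $(*)$. Hence the image of $\pi_1(U)$ in $\pi_1(M)$ is abelian. Passing to a finite subcover, we obtain part $(i)$ of Theorem \ref{main}.

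\section{Extension of cohomology classes across the exceptional divisor}\label{sec4}

By Lemma \ref{filling}$(b)$, a class of degree at least $k_0$ on $Y^*$ is zero as soon as it extends to $Y$. We shall extend classes by comparing the nerves of two covers.

Let $\mathcal U$ be a finite open cover of a connected manifold $Z$, possibly with boundary, such that every non-empty intersection of members of $\mathcal U$ is connected. Let $\mathcal N$ be its nerve, and let $\nu:Z\to\mathcal N$ be the map defined by a subordinate partition of unity.

\begin{lemma}\label{nerve}
In this situation:
\begin{itemize}
\item[$(a)$] If the image of $\pi_1(U)$ in $\pi_1(Z)$ is amenable for every $U\in\mathcal U$, then the image of $H_b^*(Z)\to H^*(Z)$ is contained in $\nu^*H^*(\mathcal N)$.
\item[$(b)$] Let $\rho:\pi_1(Z)\to\Gamma$ be a homomorphism to a discrete group. If the image of $\pi_1(U)$ in $\Gamma$ is finite for every $U\in\mathcal U$, then $\rho^*H^*(\Gamma)\subset\nu^*H^*(\mathcal N)$.
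\end{itemize}
\end{lemma}

\begin{proof}
Part $(a)$ is a theorem of Ivanov \cite[Section 6]{Iv}; another proof is given in \cite{LS}.

For $(b)$, let $p:Z'\to Z$ be the principal $\Gamma$-bundle defined by $\rho$. For a simplex $\sigma$ of $\mathcal N$, write $U_\sigma$ for the corresponding intersection. Since $U_\sigma$ is connected, $\Gamma$ acts transitively on $\pi_0(p^{-1}U_\sigma)$. The stabilizers are conjugate to the image $\Gamma_\sigma$ of $\pi_1(U_\sigma)$, which is finite.

Glue the spaces $\pi_0(p^{-1}U_\sigma)\times\sigma$ along their faces. This gives a $\Gamma$-complex $\mathcal N'$ with quotient $\mathcal N$, and the partition of unity lifts $\nu$ to an equivariant map $Z'\to\mathcal N'$. The classifying map of $\rho$ then factors as
$$Z\simeq E\Gamma\times_\Gamma Z'\longrightarrow E\Gamma\times_\Gamma\mathcal N'\longrightarrow B\Gamma.$$
The first arrow followed by the projection $q:E\Gamma\times_\Gamma\mathcal N'\to\mathcal N$ is $\nu$. Over the interior of $\sigma$, the map $q$ is a product with fibre $B\Gamma_\sigma$, which has the real cohomology of a point. By induction on the skeleta, $q^*$ is an isomorphism. So every class coming from $B\Gamma$ comes from $\mathcal N$.
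\end{proof}

\begin{prop}\label{extension}
The following classes on $Y^*$ are restrictions of classes on $Y$:
\begin{itemize}
\item[$(a)$] those in the image of $H_b^*(Y^*)\to H^*(Y^*)$;
\item[$(b)$] those in $\rho^*H^*(\Gamma)$, for any homomorphism $\rho:\pi_1(Y^*)\to\Gamma$ which sends every meridian to an element of finite order.
\end{itemize}
\end{prop}

\begin{proof}
Triangulate $Y$ so finely that each open star of a vertex which meets $E$ lies in an adapted polydisk. The open stars form a cover $\mathcal U$ whose non-empty intersections are contractible. Its nerve map $\nu:Y\to\mathcal N$ is defined on the whole of $Y$.

The set $E$ has real codimension two. So removing it from a non-empty connected open subset of $Y$ leaves a non-empty connected set. It follows that the sets $U\setminus E$, for $U\in\mathcal U$, form a cover of $Y^*$ with connected intersections and with the same nerve $\mathcal N$. We may take $\nu|_{Y^*}$ as its nerve map.

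If $U$ does not meet $E$, then $U\setminus E$ is contractible. Otherwise $U\setminus E\subset\Delta\setminus E$ for an adapted polydisk $\Delta$. By $(*)$, the image of $\pi_1(U\setminus E)$ in $\pi_1(Y^*)$ is abelian, hence amenable. In case $(b)$, its image in $\Gamma$ lies in a group generated by finitely many commuting elements of finite order, hence it is finite.

By Lemma \ref{nerve}, each class in the statement has the form $(\nu|_{Y^*})^*\beta$ with $\beta\in H^*(\mathcal N)$. It is therefore the restriction of $\nu^*\beta\in H^*(Y)$.
\end{proof}

Now let $k\geq k_0$. Gromov's mapping theorem \cite{Gro,Iv} says that a map between connected CW-complexes which is an isomorphism on fundamental groups is an isomorphism on bounded cohomology. By Lemma \ref{filling}$(a)$, every element of $H_b^k(M)$ is thus the restriction of an element of $H_b^k(Y^*)$. The image of the latter in $H^k(Y^*)$ extends to $Y$ by Proposition \ref{extension}$(a)$, so it is zero by Lemma \ref{filling}$(b)$. Restricting to $M$ gives part $(ii)$ of Theorem \ref{main}.

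\section{Actions on non-positively curved spaces}\label{sec5}

To apply Proposition \ref{extension}$(b)$ we must control the meridians. Here we use that $E$ is contracted to points, through the ampleness of $-\sum m_iE_i$.

\subsection{Translation lengths}
Let $H$ be a complete CAT(0) space. The translation length of an isometry $\alpha$ is $|\alpha|=\inf_x d(x,\alpha x)$, and it depends only on the conjugacy class of $\alpha$. The isometry is semisimple if the infimum is attained.

\begin{lemma}\label{translation}
Let $\gamma$ be a semisimple isometry of $H$ with $|\gamma|>0$. There is a homomorphism $\tau$ from the centralizer of $\gamma$ to $\bR$ such that $\tau(\gamma)=|\gamma|$ and $|\tau(\alpha)|\leq|\alpha|$ for every $\alpha$ in the centralizer.
\end{lemma}

\begin{proof}
By \cite[II.6.8]{BH}, the union of the axes of $\gamma$ is a closed convex set isometric to a product $H_0\times\bR$, on which $\gamma$ acts by $(x,t)\mapsto(x,t+|\gamma|)$. An isometry $\alpha$ commuting with $\gamma$ preserves this set and acts on it by $(x,t)\mapsto(\alpha_0x,t+\tau(\alpha))$. This defines the homomorphism $\tau$.

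The isometry $\alpha$ moves every point of $H_0\times\bR$ by at least $|\tau(\alpha)|$. The nearest point projection $H\to H_0\times\bR$ commutes with $\alpha$ and does not increase distances. So $\alpha$ moves every point of $H$ by at least $|\tau(\alpha)|$.
\end{proof}

\subsection{The meridians}
Comparing translation lengths of fibres is a known way of obstructing non-positive curvature on graph $3$-manifolds; see B. Leeb \cite{Lb}. We apply it to circle bundles over curves in $E$, together with the maximum argument of the negativity lemma of birational geometry. For linear representations, the analogous statement is M. Kashiwara's theorem on quasi-unipotence \cite{Ka}.

\begin{prop}\label{meridians}
Suppose that $\pi_1(Y^*)$ acts by semisimple isometries on a complete CAT(0) space. Then every meridian of $E$ has a fixed point.
\end{prop}

\begin{proof}
Let $\ell_j\geq0$ be the translation length of a meridian of $E_j$. As the action is semisimple, it suffices to show that all the $\ell_j$ are zero. Suppose that
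$$\lambda:=\max_j\frac{\ell_j}{m_j}>0,$$
and choose $i$ with $\ell_i=\lambda m_i$.

By Bertini's theorem, the projective manifold $E_i$ contains a smooth connected compact curve $C$ which is transverse in $E_i$ to each $E_i\cap E_j$ and avoids the points where three components of $E$ meet. If $n=2$, take $C=E_i$. Let $q_1,\dots,q_r$, with $r\geq0$, be the points where $C$ meets the other components, and let $E_{j(a)}$ be the other component through $q_a$. Put $e:=C\cdot E_i$. Since $-\sum m_jE_j$ has positive degree on $C$, we have
\begin{equation}\label{negative}
\sum_{a=1}^r m_{j(a)}<-e\,m_i.
\end{equation}

Consider a thin normal disk bundle of $E_i$, restricted over $C$. Its Euler number is $e$. Near each $q_a$ we choose it to be a product in adapted coordinates, with the fibre over $q_a$ contained in $E_{j(a)}$. If it is thin enough, it meets $E$ exactly in $C$ and in the fibres over the points $q_a$.

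Remove from $C$ small open disks around the $q_a$, and let $S\subset Y^*$ be the boundary circle bundle over what remains. The class $\gamma$ of a fibre is a meridian of $E_i$, and it is central in $\pi_1(S)$ because the bundle is oriented. Let $\gamma_a\subset S$ be the boundary of a section of the circle bundle over the disk around $q_a$. It is a meridian of $E_{j(a)}$. By the definition of the Euler number we have Mumford's relation \cite{Mu}
\begin{equation}\label{relation}
e[\gamma]+\sum_{a=1}^r[\gamma_a]=0\qquad\text{in } H_1(S;\bZ).
\end{equation}

The group $\pi_1(S)$ acts by isometries which commute with $\gamma$, and $|\gamma|=\ell_i>0$. So Lemma \ref{translation} gives a homomorphism $\tau:\pi_1(S)\to\bR$, which factors through $H_1(S;\bZ)$, with $\tau(\gamma)=\ell_i$ and $|\tau(\gamma_a)|\leq\ell_{j(a)}$. Applying it to \eqref{relation} and using \eqref{negative}, we find
$$-e\,\ell_i=\sum_{a=1}^r\tau(\gamma_a)\leq\sum_{a=1}^r\ell_{j(a)}\leq\lambda\sum_{a=1}^r m_{j(a)}<-e\,\lambda m_i=-e\,\ell_i.$$
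This is a contradiction.
\end{proof}

Let $\rho:\pi_1(M)\to\Gamma$ be a homomorphism to a non-positively curved group. By Lemma \ref{filling}$(a)$ we may regard it as defined on $\pi_1(Y^*)$. By Proposition \ref{meridians}, the image of each meridian fixes a point, so it has finite order. By Proposition \ref{extension}$(b)$, the classes in $\rho^*H^k(\Gamma)\subset H^k(Y^*)$ extend to $Y$. For $k\geq k_0$ they are zero by Lemma \ref{filling}$(b)$, and so are their restrictions to $M$. This gives part $(iii)$ and completes the proof of Theorem \ref{main}.

\section{Consequences and examples}\label{sec6}

A strictly pseudoconvex CR manifold is orientable, because its contact distribution is complex and the Levi form coorients it. Note also that $2n-1\geq n+1$.

\begin{proof}[Proof of Corollary \ref{cor1}]
The simplicial volume of a closed connected oriented manifold is positive if and only if the comparison map is non-zero in the top degree \cite{Gro}. So it vanishes for $M$, by part $(ii)$ of Theorem \ref{main}.

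Let $g:M\to N$ be a map to a closed connected oriented non-positively curved manifold of the same dimension. By the Cartan--Hadamard theorem, $N$ is a classifying space for the non-positively curved group $\pi_1(N)$. By part $(iii)$, the map $g^*$ is zero on $H^{2n-1}(N)$, so $g$ has degree zero.

Applying this to the identity map shows that $M$ itself has no metric of non-positive curvature. The last assertion follows, since spherical CR manifolds, holomorphically fillable contact manifolds and links all carry strictly pseudoconvex CR structures.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
R. Sauer \cite{Sa} proved that all $L^2$-Betti numbers of the universal cover of a closed aspherical $m$-manifold vanish if the manifold has an open cover of multiplicity at most $m$ whose members have amenable image in the fundamental group. Part $(i)$ of Theorem \ref{main} provides such a cover.

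If $\pi_1(M)$ were word hyperbolic, the comparison map would be onto in all degrees at least two, by I. Mineyev's theorem \cite{Mi}. This contradicts part $(ii)$ in the top degree. If $\pi_1(M)$ were a subgroup of a CAT(0) group, it would be non-positively curved. Part $(iii)$, applied to the identity of $\pi_1(M)$, would then give $H^{2n-1}(M)=0$, which is false.
\end{proof}

\begin{example}
Let $\Gamma$ be a torsion-free cocompact lattice in $SL_3(\bR)$. The closed $5$-manifold $\Gamma\backslash SL_3(\bR)/SO(3)$ is non-positively curved, so it has no strictly pseudoconvex CR structure. By property (T), all its finite covers have $b_1=0$. In dimension five the criterion of \cite{Bu,PP} involves only products of classes of degree one, so it gives no information on this manifold or on its covers.
\end{example}

\begin{example}
For each $n\geq3$, statements $(ii)$ and $(iii)$ can fail in degree $n$ when $M$ is not a link. Let $N$ be a closed oriented hyperbolic $n$-manifold. There is a closed oriented $n$-manifold $N'$ with $\chi(N')=0$ and a map $N'\to N$ of degree one. For odd $n$, take $N'=N$. For even $n$, start from $N\#N$, whose Euler characteristic is even, and take connected sums with copies of $S^1\times S^{n-1}$ or of $S^2\times S^{n-2}$.

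The unit cotangent bundle $M$ of $N'$ is the boundary of a Grauert tube, so it is a strictly pseudoconvex CR manifold of dimension $2n-1$. Since the Euler class is zero, the Gysin sequence shows that $H^n(N)\to H^n(M)$ is injective. A generator of $H^n(N)$ is a bounded class, and it is a class of the non-positively curved group $\pi_1(N)$.
\end{example}

\begin{example}
The hypothesis $n\geq3$ is needed in the general case. Schwartz's hyperbolic $3$-manifolds \cite{Sch} have positive simplicial volume, and the flat torus $T^3$ bounds a Stein domain in $(\bC^*)^2$.

Semisimplicity is needed in part $(iii)$. The link of a cone over an abelian variety of dimension $n-1$ is a Heisenberg nilmanifold. It is aspherical, so its top cohomology class comes from its fundamental group. This group acts freely and properly on complex hyperbolic $n$-space, but it does so by parabolic isometries.
\end{example}

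\end{document}
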